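# Geodesically convex optimization in polynomial time on symmetric spaces and analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ellipsoid method minimizes a Lipschitz convex function on $\mathbb R^d$ in time polynomial in $d$ and $\log(1/\varepsilon)$. Whether this is possible for geodesically convex functions is an open problem of Criscitiello, Martínez-Rubio and Boumal, previously solved only in constant curvature. We solve it for every Riemannian symmetric space, including the positive definite matrices with the affine-invariant metric. The algorithm is deterministic and converges linearly, without smoothness or strong convexity. On a general real-analytic manifold, it runs in time polynomial in the dimension, in $\log(1/\varepsilon)$, and in the ratio of the domain radius to the radius of analyticity. The key fact is geometric. Convexity of a small set forces the distortion of normal coordinates to be controlled in the set's own norm, however thin the set is.

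## 1. Introduction

Let $\mathcal M$ be a complete Riemannian manifold of dimension $d\ge2$. A set is *g-convex* if any two of its points are joined by a unique minimizing geodesic, and that geodesic stays in the set. Let $Q=B(x_0,r)$ be a closed g-convex ball. Let $f:Q\to\mathbb R$ be $M$-Lipschitz and convex along geodesics. A query at $y\in Q$ returns $f(y)$ and a subgradient $g$, so that
$$f(z)\ge f(y)+\langle g,\log_yz\rangle\qquad(z\in Q).$$
Given $\varepsilon\in(0,1)$, we seek an *$\varepsilon$-solution*: a point $x\in Q$ with $f(x)-f^*\le\varepsilon Mr$, where $f^*=\min_Qf$. If $|\mathrm{Sec}|\le\kappa$, put $\zeta=r\sqrt\kappa/\tanh(r\sqrt\kappa)\asymp1+r\sqrt\kappa$.

Criscitiello, Martínez-Rubio and Boumal [5] ask for a deterministic algorithm with $\mathrm{poly}(\zeta,d)\log(1/\varepsilon)$ queries and $\mathrm{poly}(\zeta,d)$ arithmetic operations per query. They single out the positive definite matrices as the most common manifold in applications. The question was raised informally in [1] and [11].

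### Previous results

- On Hadamard manifolds, the subgradient method uses $O(\zeta/\varepsilon^2)$ queries [15]. This is optimal among dimension-free bounds [3, 13].
- Rusciano's centerpoint method [11] uses $O(\zeta d^2\log(1/\varepsilon))$ queries on Hadamard manifolds. No efficient way to compute its iterates is known.
- In constant curvature, some charts send all geodesics to lines, so the Euclidean ellipsoid method applies. This gives $O(\zeta d^2\log^2(1/\varepsilon))$ queries [5], improved to $O(d^2(\zeta+\log(1/\varepsilon)))$ in hyperbolic space [14]. By Beltrami's theorem, no other manifold has such charts.
- Other efficient methods with linear convergence need more structure. Examples are second-order robustness [1, 2] and self-concordant barriers [8]. The linear rates in the framework of Zhou and Sugiyama [16] need strong convexity, together with smoothness or exact proximal steps.

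### New results

An *operation* is one of the following: an arithmetic operation, square root or comparison on real numbers; a query to $f$; or an evaluation of $\exp$, $\log$ or their first differentials. For positive definite matrices, these geometric maps have explicit formulas in terms of symmetric eigendecompositions. Throughout, $O(\cdot)$ hides only absolute constants.

**Theorem 1 (symmetric spaces).** *Let $\mathcal M$ be a Riemannian symmetric space with $|\mathrm{Sec}|\le\kappa$. A deterministic algorithm finds an $\varepsilon$-solution in*
$$d^{O(1)}\,\zeta\,\log(2/\varepsilon)$$
*operations, with $d^{O(1)}$ operations between consecutive queries.*

This is the guarantee requested in [5], for symmetric spaces of every type and rank. The linear dependence on $\zeta$ is optimal up to logarithmic factors, already in hyperbolic space [4].

**Theorem 2 (analytic manifolds).** *Let $0<\rho\le r$. Suppose that on the $\rho$-neighbourhood of $Q$ the injectivity radius is at least $\rho$, and the curvature tensor satisfies, in operator norm,*
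$$\|\nabla^kR\|\le k!\,\rho^{-k-2}\qquad(k\ge0).$$
*A deterministic algorithm finds an $\varepsilon$-solution in $\frac r\rho\,\big(d+\log\frac1\varepsilon\big)^{O(1)}$ operations.*

Every real-analytic Riemannian manifold satisfies this hypothesis for some $\rho>0$, since $Q$ is compact. No sign condition on the curvature is needed.

The proof also gives a version of John's theorem.

**Theorem 3.** *Let $\mathcal M$ be a simply connected symmetric space with $-\kappa\le\mathrm{Sec}\le0$. Let $X\subset\mathcal M$ be compact and g-convex, with nonempty interior. There are a point $x\in X$ and an origin-centred ellipsoid $E\subset T_x\mathcal M$ with*
$$E\subset\log_xX\subset d^{O(1)}\big(1+\sqrt\kappa\operatorname{diam}X\big)E.$$

**Limitations.** The exponents are very large, and the algorithm is not practical. We count real operations and do not analyse bit complexity. The question in [5] is posed under a curvature bound alone, and in that generality it remains open.

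### Outline

Let $K$ be a small g-convex set, viewed in normal coordinates at one of its points. Geodesics deviate from straight lines by about $(\operatorname{diam}K)^3$. This error can be exponentially larger than the width of $K$, so comparison theorems do not suffice.

We measure errors instead in the norm with unit ball $\operatorname{conv}(K\cup-K)$. Any map built by joining points of $K$ by geodesics takes values in $K$, so it is bounded by $1$ in this norm. By analyticity it is very close to a polynomial of moderate degree. Markov's inequality then bounds its derivatives in the same norm (Sections 2 and 3). In a symmetric space, the Jacobi identity makes the degree independent of the width of $K$ (Section 4).

These estimates let us compute the shape of a sublevel set up to a polynomial factor (Section 5). We then move to an approximate centre and lower the level (Section 6).

Several ingredients are classical. Volume-doubling exchanges go back to Lenstra [9], and the outer loop is a method of centres. We also use the perceptron argument. The boundary search in Section 5 is in the spirit of Yudin and Nemirovski's use of membership oracles (see [6, §4.3]). Localization to small balls appears in [5, 10].

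## 2. Holomorphic extension of geodesics

Fix $x\in\mathcal M$ and $\rho>0$. Assume that, throughout $B(x,\rho)$, the injectivity radius is at least $\rho$ and $|\mathrm{Sec}|\le\rho^{-2}$. Identify points near $x$ with vectors in $V=T_x\mathcal M$ through $\exp_x$, and write $|\cdot|_x$ for the Riemannian norm. By Rauch's theorem, $\exp_x$ is $2$-Lipschitz on the ball of radius $\rho$.

For $u,v$ near $0$, let $t\mapsto G(u,v,t)$ be the minimizing geodesic from $u$ (at $t=0$) to $v$ (at $t=1$), in these coordinates. Put
$$L(u,v)=\partial_tG(u,v,0),\qquad A_u=\partial_vL(u,0).$$
Thus $L(u,v)$ is $\log_uv$ in coordinates. Lines through $0$ are geodesics, and we have
$$L(0,v)=v,\quad L(u,\alpha u)=(\alpha-1)u,\quad L(u,G(u,v,t))=tL(u,v),\quad \partial_vL(u,u)=I.\tag{1}$$
In particular, $A_0=I$ and $A_uu=u$.

Let $R_z$ be the curvature tensor at $z$, parallel transported to $x$ along the radial geodesic. A norm $N$ on $V\otimes\mathbb C$ is a *control norm* if

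- $N(v)\ge|v|_x/\rho$ for real $v$, and
- $z\mapsto R_z$ extends holomorphically to $\{N(z)<1\}$, where it satisfies $N(R_z(a,b)c)\le N(a)N(b)N(c)$.

**Lemma 4.** *There is an absolute $c_1\in(0,1)$ such that, for every control norm, $G$ extends holomorphically to $\{N(u)<c_1,\ N(v)<c_1,\ |t|<10\}$, with*
$$N(G(u,v,t))\le30\max\{N(u),N(v)\}.$$

*Proof.* Let $S_z$ be $(d\exp_x)_z$ followed by radial parallel transport back to $x$. The field $J(t)=tS_{tz}w$ solves
$$J''+R_{tz}(J,z)z=0,\qquad J(0)=0,\quad J'(0)=w.$$
This equation extends $S_z$ holomorphically to $N(z)<1$. Comparison with $j''=j$ shows that $S_z-I$ has $N$-operator norm at most $\sinh1-1<1/5$.

In the radially parallel frame, the connection form is $\omega_z(w)=\int_0^1R_{tz}(z,J(t))\,dt$. The Christoffel map in normal coordinates is
$$\Gamma_z(w,w')=S_z^{-1}\big((\partial_wS)_zw'+\omega_z(w)S_zw'\big).$$
It is holomorphic. By Cauchy's estimates, $\Gamma$ and its first derivative have $N$-operator norm $O(1)$ on $N(z)\le1/2$.

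The geodesic from $u$ to $v$ solves
$$\gamma(t)=(1-t)u+tv+t\int_0^1(1-s)\Gamma_\gamma(\gamma',\gamma')\,ds-\int_0^t(t-s)\Gamma_\gamma(\gamma',\gamma')\,ds.$$
Let $m=\max\{N(u),N(v)\}$. Consider holomorphic curves on $|t|<10$ with $N(\gamma),N(\gamma')\le30m$, in the $C^1$ supremum norm. The affine term has size at most $21m$. The integral terms have size $O(m^2)$ and Lipschitz constant $O(m)$.

So for $m<c_1$, with $c_1$ small, the right side is a contraction. Its iterates are holomorphic in $(u,v,t)$ and converge uniformly. For real data, the limit is a geodesic of length $O(m\rho)<\rho$, which is therefore minimizing. ∎

## 3. Convex sets control their own distortion

Fix $c_0=10^{-5}c_1$. A *body* is a compact g-convex set $K\subset B(x,c_0\rho)$ that contains $x$ and has nonempty interior. As a subset of $V$, it is star-shaped about $0$, but it need not be convex. Put
$$C=\operatorname{conv}(K\cup-K)\subset V.$$
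From now on, $\|\cdot\|$ is the norm with unit ball $C$, and $\|\cdot\|_*$ is its dual. Call $K$ *$D$-tame* if some control norm satisfies
$$2^{-D}\|v\|\le N(v)\le c_0\|v\|\qquad(v\in V).$$

We always take $D$ to be an integer with $D\ge\max\{d,D_0\}$, and we set
$$P=D^{c_2},\qquad\mathcal G=\{0,1/P,2/P,\dots,1\}.$$
Here $c_2$ is a large absolute integer, determined by the next proposition. The absolute constant $D_0$ is then enlarged so that
$$P\ge10^4d^2,\qquad P\ge10^4\ln P,\qquad P\ge32/c_0,\qquad2^{-D}\le P^{-300}.$$

**Proposition 5.** *Let $K$ be a $D$-tame body.*

**(a)** *For $u,p,q\in K$, let*
$$F(\alpha_1,\alpha_2,\alpha_3,t_1,t_2)=G\big(\alpha_1q,\ \alpha_2G(\alpha_3u,p,t_1),\ t_2\big).$$
*On $[-1/P,1+1/P]^5$, all partial derivatives of $F$ of order at most $3$ have $\|\cdot\|$-norm at most $P$.*

**(b)** *Let $e_1,\dots,e_d\in K$ be a basis of $V$, and use it as coordinates. If $K\subset[-\Lambda,\Lambda]^d$ and $0<\tau\le1/(4d^2P\Lambda)$, then $[\tau/4,3\tau/4]^d\subset K$.*

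**(c)** *On $\{\|u\|,\|v\|\le1/P\}$, the derivatives of $L$ of order at most $3$ have operator norm at most $P$. Here $V$ carries $\|\cdot\|$, and $V\times V$ carries the corresponding maximum norm.*

**(d)** *Let $\|u\|,\|v\|,\|v'\|\le2$, and let $b$ be a linear functional. Let $\varphi(t)$ be either $\langle b,G(u,v,t)\rangle$ or $\langle b,L(u,(1-t)v+tv')\rangle$. Then on $[0,1]$,*
$$|\varphi'|,\ |\varphi''|\le P\Big(\max_{\mathcal G}|\varphi|+2^{-D}\|b\|_*\Big).$$

*Proof.* We first recall Markov's inequality and approximate by polynomials.

*Markov's inequality.* A real polynomial $\psi$ of degree at most $n$ satisfies $\sup_{[0,1]}|\psi'|\le2n^2\sup_{[0,1]}|\psi|$. This has the following standard consequence (compare [12]). Let $\psi$ be a polynomial map of degree at most $n$ between normed spaces. Suppose it is bounded by $2$ on a convex set $\Omega$ that contains a ball of radius $\varrho$. Then
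$$\|d^k\psi\|\le6\,(4n^2/\varrho)^k\quad\text{within distance }\varrho/(4n^2)\text{ of }\Omega.\tag{2}$$
To see this, let $q$ be the centre of the ball, $y\in\Omega$, and $\|v\|\le\varrho$. Write $v=(q+v-y)-(q-y)$, and apply the one-variable inequality on the segments from $y$ to $q+v$ and from $y$ to $q$. Iterating gives $\|d^k\psi\|\le2(4n^2/\varrho)^k$ on $\Omega$. Taylor's formula then gives (2).

*Polynomial approximation.* Let $n=3D$. By Lemma 4, $F$ is holomorphic on the polydisc of radius $10$, with $N(F)\le1$. Its Taylor polynomial $F_n$ of total degree $n$ satisfies $N(F-F_n)\le2^{-n}$ on the polydisc of radius $5$. By Cauchy's estimates and tameness, $F-F_n$ and its derivatives of order at most $4$ have $\|\cdot\|$-norm $O(4^{-D})$ on $[-2,2]^5$.

The same argument applies to $G$, with the norm $\max\{N(u)/c_0,N(v)/c_0,|t|\}$ on its arguments. It gives a polynomial $G_n$ with the same error bounds on $\{\|u\|,\|v\|,|t|\le2\}$.

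We prove each assertion for all integers $P\ge D^{O(1)}$, and then take the largest exponent.

(a) By g-convexity, $F([0,1]^5)\subset K\subset C$. Hence $\|F_n\|\le2$ on this cube. Apply (2).

(b) Part (a) and the identity $L(w,q)=-\partial_tG(q,w,1)$ give, for $u,p,q\in K$ and $t\in[0,1]$,
$$\begin{gathered}\|L(u,p)\|\le P,\qquad\|G(u,p,t)-u-tL(u,p)\|\le Pt^2,\\ \|L(G(u,p,t),q)-L(u,q)\|\le Pt.\end{gathered}\tag{3}$$
For $t\in[0,\tau]^d$, define $u_0=0$, $u_j=G(u_{j-1},e_j,t_j)$ and $\Psi(t)=u_d\in K$. By (1) and (3), $\|L(u_j,e_i)-e_i\|\le P(t_1+\dots+t_j)$. Therefore
$$\Big\|\Psi(t)-\sum_jt_je_j\Big\|\le P\Big(\sum_jt_j\Big)^2\le Pd^2\tau^2.$$
In coordinates, $|\Psi(t)-t|_\infty\le\Lambda Pd^2\tau^2\le\tau/4$. For $z\in[\tau/4,3\tau/4]^d$, the continuous map $t\mapsto z+t-\Psi(t)$ thus sends $[0,\tau]^d$ into itself. A Brouwer fixed point satisfies $z=\Psi(t)\in K$. This argument works for any $P$ for which (a) holds.

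(c) Choose $e_1,\dots,e_d\in K$ with maximal absolute determinant. By Cramer's rule, $K\subset[-1,1]^d$, so $|v|_\infty\le\|v\|$. By (b), $K$ contains $[\tau/4,3\tau/4]^d$ for some $\tau=D^{-O(1)}$.

Since $K$ is star-shaped, it contains the convex hull $\Omega_0$ of this cube and $0$. The set $\Omega_0$ contains a $\|\cdot\|$-ball of radius $\tau/4$. Moreover, $G$ maps $\Omega_0\times\Omega_0\times[0,1]$ into $K$. Apply (2) to $G_n$ near $(0,0,0)$, with $k\le4$.

(d) The function $\varphi$ is within $2^{-D}\|b\|_*$, in $C^2[0,1]$, of a polynomial $\psi$ of degree at most $n$. Markov's inequality gives
$$\sup|\psi|\le\max_{\mathcal G}|\psi|+(n^2/P)\sup|\psi|.$$
For $P\ge9n^4$, this yields $\sup|\psi|\le2\max_{\mathcal G}|\psi|$. Hence $|\psi'|,|\psi''|\le8n^4\max_{\mathcal G}|\psi|$, which proves (d). ∎

We record four more consequences of (a). Let $\bar u,p\in K$ and $u=\alpha\bar u$, with $1\le\alpha\le1+1/P$. For $0\le h,t\le1/P$ and $0\le\beta\le1$,
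$$\|L(u,p)-L(\bar u,p)\|\le P(\alpha-1),\tag{4}$$
$$\|G(u,p,-h)-u+hL(u,p)\|\le Ph^2,\tag{5}$$
$$\|L(u,\beta p)+u-\beta A_up\|\le P\beta^2,\tag{6}$$
$$\big\|L\big(u,(1-t)G(u,p,-h)\big)+tu+hL(u,p)\big\|\le Pth.\tag{7}$$
The first three follow from Taylor's formula. In (7), the vector on the left vanishes when $t=0$ or $h=0$, by (1), and its mixed derivative has norm at most $P$.

## 4. Small bodies in symmetric spaces are tame

**Proposition 6.** *There is an absolute $c_3\in(0,c_0]$ such that, in a symmetric space, every body $K\subset B(x,\delta)$ with $\delta=c_3\rho/\sqrt d$ is $D$-tame. Here $D=O(d\log d)$ depends only on $d$.*

*Proof.* The curvature is parallel, so $R_z=R$ is constant. Also, $V$ is a subspace of a Lie algebra in which $R(a,b)c=-[[a,b],c]$; see [7, Chapter IV].

Let $\nu$ be the maximum of $2$ and the operator norm of $R$ for $\|\cdot\|$. It is finite, but we have no bound on it yet. We prove tameness with $D=O(d\log(d\nu))$, and then use that to bound $\nu$.

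*Step 1: products of operators.* For $a,b\in C/c_0$, consider the operator $U=\operatorname{ad}_a\operatorname{ad}_b$ on $V$. It is given by $Uv=R(b,v)a$. Its $\|\cdot\|$-operator norm is at most $\nu/c_0^2$. Its Riemannian operator norm is $O(\delta^2/(c_0\rho)^2)$, which is at most $\eta:=1/(8d)$ if $c_3$ is small.

By John's theorem, there is a centred ellipsoid $E$ with $E\subset C\subset\sqrt d\,E$. Let $w_1\ge\dots\ge w_d$ be the Riemannian lengths of its principal semi-axes, and use these semi-axes as a basis. The two operator bounds give
$$|U_{ij}|\le\eta\min\{H,\ w_j/w_i\},\qquad H:=\frac{\sqrt d\,\nu}{c_0^2\,\eta}.$$
Define weights by $\tilde w_d=1$ and $\tilde w_i/\tilde w_{i+1}=\min\{H,w_i/w_{i+1}\}$. Then
$$|U_{ij}|\le\eta\,\tilde w_j/\tilde w_i\qquad\text{for all }i,j.$$
Indeed, if $i\le j$, then $w_j/w_i\le\tilde w_j/\tilde w_i$. If $i>j$, then $\tilde w_j/\tilde w_i$ either equals $w_j/w_i$ or is at least $H$.

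The weights telescope in a matrix product. So every entry of a product of $m$ such operators is at most $(d\eta)^mH^{d-1}=8^{-m}H^{d-1}$ in absolute value. For $v\in C/c_0$, this gives
$$\|U_1\cdots U_mv\|\le8^{-m}\Theta,\qquad\Theta:=d^{3/2}H^{d-1}/c_0.\tag{8}$$

*Step 2: a control norm.* A *monomial* is an element of $C/c_0$, or a vector $R(a,b)c$ in which $a,b,c$ are monomials.

By the Jacobi identity $\operatorname{ad}_{[a,b]}=[\operatorname{ad}_a,\operatorname{ad}_b]$, the adjoint of any bracketing of $k$ elements is a signed sum of $2^{k-1}$ products of their adjoints. By induction, the bracketing itself is a signed sum of at most $2^{k-1}$ terms $\operatorname{ad}_{a_1}\cdots\operatorname{ad}_{a_{k-1}}a_k$, where the $a_i$ are the given elements in some order.

A monomial $\mu$ with $2m+1$ leaves is therefore a signed sum of at most $4^m$ vectors of the form in (8). It follows that
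$$\|\mu\|\le\Theta,\qquad|\mu|_x\le(4\eta)^m\delta/c_0\le\rho.$$

Let $N$ be the gauge of the complex absolutely convex hull of all monomials. The monomials form a bounded spanning set, so $N$ is a norm. The hull is closed under $R$, so $N(R(a,b)c)\le N(a)N(b)N(c)$. It contains $C/c_0$, so $N\le c_0\|\cdot\|$ on $V$. For real $v$, taking real parts of the coefficients shows that $\|v\|\le\Theta N(v)$ and $|v|_x\le\rho N(v)$.

Thus $K$ is $D_\nu$-tame for an integer $D_\nu=O(d\log(d\nu))$ with $D_\nu\ge\max\{d,D_0\}$.

*Step 3: bounding $\nu$.* The geodesic equation gives $\partial_v^2L(z,z)=\Gamma_z$. At the origin of normal coordinates,
$$R(a,b)c=(\partial_a\Gamma)(b,c)-(\partial_b\Gamma)(a,c).$$
Proposition 5(c), applied with $D_\nu$, now gives
$$\nu\le2D_\nu^{c_2}\le\big(O(d\log(d\nu))\big)^{c_2}.$$
This forces $\nu\le d^{O(1)}$. Hence $D_\nu=O(d\log d)$. ∎

## 5. Rounding a body

For a basis $e=(e_1,\dots,e_d)$, write $\square_e=\{\sum_jt_je_j:|t_j|\le1\}$.

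In this section $K$ is a $D$-tame body with a membership test. We also assume that, for $u\notin K$ with $\|u\|\le2$, we can compute a nonzero functional $b$ with
$$\langle b,L(u,v)\rangle\le0\qquad\text{for all }v\in K.\tag{9}$$
The algorithm never evaluates $\|\cdot\|$ or $N$.

**Proposition 7.** *Given a basis $e^0$ with $\square_{e^0}\subset K\subset P^{104}\square_{e^0}$, one can deterministically find a basis $e_1,\dots,e_d\in K$ with $K\subset P^{50}\square_e$. This takes $P^{O(1)}$ operations, membership tests and calls to (9).*

### 5.1 Exchanges

We maintain a basis $e$ of points of $K$, initially $e^0$. In the rest of this section we use its coordinates, write $|\cdot|$ for their Euclidean norm, and identify functionals with vectors.

An *exchange point* is a point $p\in K$ with $|p|_\infty>2$. Whenever we find one, we replace an $e_j$ with $|p_j|>2$ by $p$, and restart. This more than doubles the absolute determinant. By Hadamard's inequality, there are at most $d\log_2(\sqrt d\,P^{104})$ restarts.

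At each start, we first test whether some $e^0_j$ is an exchange point. Suppose none is, and put $\Lambda=\max_{v\in K}|v|$. Then
$$\Lambda\le P^{105},\qquad\|v\|\le\sqrt d\,|v|,\qquad|v|\le\Lambda\|v\|,\qquad\{|v|\le P^{-105}\}\subset K.\tag{10}$$
The first bound holds because $\square_{e^0}\subset[-2d,2d]^d$. The second holds because $\pm e_j\in C$. The last follows from the second and $C\subset P^{104}\square_{e^0}\subset P^{104}K$. Dually, $\|b\|_*\le\Lambda|b|$.

It remains to find an exchange point whenever $\Lambda\ge P^{50}$.

### 5.2 From curved cuts to linear cuts

We would like to replace (9) by its linearization $A_u^{\mathsf T}b$ at the base point. However, this vector might be much smaller than $b$, and then the error in (6) would dominate. The following procedure moves $u$ towards the base point, almost radially, until this cannot happen. Set
$$\theta=P^{-10},\qquad\sigma=P^{-230}.$$

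**Probe$(w)$**, for $|w|=1$. Put $u=3\sqrt d\,w$. If $u\in K$, return it as an exchange point. Otherwise, perform the steps below. To *move* means to replace $u$ and return to step 1. Thus $u\notin K$ throughout.

1. Let $\bar u=(1-\sigma)u$. If $\bar u\notin K$, move to $\bar u$.
2. Let $T_1=\{(1-\frac t2)u\pm\frac t2\theta|u|e_j:\ t\in\mathcal G\setminus\{0\},\ j\le d\}$. If a point of $T_1$ lies outside $K$, move to it.
3. Now $T=T_1\cup\{te_j:t\in\mathcal G,\ j\le d\}$ lies in $K$. If some $G(\bar u,p,t)$ with $p\in T$ and $t\in\mathcal G$ is an exchange point, return it.
4. Put $h=\sigma\theta|u|/P^2$. If $u_p=(1-\sigma)G(u,p,-h)$ lies outside $K$ for some $p\in T$, move to it.
5. Obtain $b$ as in (9). Return $a=A_u^{\mathsf T}b$, normalized to length one.

**Lemma 8.** *Probe$(w)$ stops after $P^{O(1)}$ steps. If it does not return an exchange point, it returns a unit vector $a$ such that, for some $m\in(0,1]$,*
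$$\langle a,w\rangle\ge m-P^{-9},\tag{11}$$
$$\textstyle\sum_ja_j\le6dP^7m-1,\tag{12}$$
$$\langle a,v\rangle\le P^{40}+2P^{-11}\Lambda\qquad\text{for all }v\in K.\tag{13}$$

*Proof. Termination and drift.* We claim that every move has the form
$$u'=(1-t)u+t\xi,\qquad\sigma\le t\le\tfrac12,\quad|\xi|\le\theta|u|.$$
In particular $|u|$ decreases, so $|u|\le3\sqrt d$ and $h\le\sigma$ throughout.

The claim is clear for steps 1 and 2. If step 4 is reached, all the grid points in step 3 lie in $[-2,2]^d$. Proposition 5(d), applied to the coordinate functionals, gives $|L(\bar u,p)|_\infty\le3P$. By (4), (5) and (10),
$$|G(u,p,-h)-u|\le h\big(3\sqrt d\,P+2P^{106}\sigma+P^{106}h\big)\le hP^2=\sigma\theta|u|.$$
This proves the claim for step 4, with $t=\sigma$.

A move multiplies $|u|$ by at most $1-t/2$, and changes $u/|u|$ by at most $4t\theta$. Since $u\notin K$, we have $|u|>P^{-105}$ by (10). Summing over the moves gives
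$$\textstyle\sum t\le2\ln(3\sqrt d\,P^{105})\le P/4.$$
So there are at most $P/\sigma$ moves, and the final direction $u/|u|$ is within $P\theta=P^{-9}$ of $w$.

Now suppose that step 5 is reached. Define
$$\ell(v)=\langle b,L(u,v)\rangle,\qquad s=\langle b,u\rangle,\qquad m=s/|u|,\qquad W=\max_{p\in T}|\ell(p)|.$$
Then $\ell\le0$ on $K$, and $s=-\ell(0)\ge0$. For $a=A_u^{\mathsf T}b$, we have $\langle a,u\rangle=s$.

*A lower bound on $W$.* Choose $e'\in\{\pm e_j\}$ with $\langle b,e'\rangle\le-|b|/\sqrt d$. Let $v'=(u+\theta|u|e')/2$ and $\varphi(t)=\ell((1-t)u+tv')$. On $\mathcal G$ we have $|\varphi|\le W$. By (1),
$$\varphi'(0)=\langle b,v'-u\rangle\le-\frac{\theta|u||b|}{2\sqrt d}.$$
Proposition 5(d) gives $\theta|u||b|/(2\sqrt d)\le P(W+P^{-195}|b|)$. Since $\theta|u|\ge P^{-115}$, it follows that
$$W\ge\theta|u||b|/P^2>0,\qquad\text{and hence}\qquad\|b\|_*\le P^{222}W.\tag{14}$$

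*An upper bound on $W$.* Choose $p\in T$ with $\ell(p)=-W$. Step 4 made no move, so $u_p\in K$. By (7) and (14),
$$0\ge\ell(u_p)\ge-\sigma s+hW-P\sigma h\|b\|_*\ge-\sigma s+hW/2.$$
Therefore
$$W\le2\sigma s/h=2P^{12}m.\tag{15}$$
In particular, $m>0$ and $a\ne0$. Rescale $b$ so that $|a|=1$. Then $m=\langle a,u/|u|\rangle\le1$ and $s\le Pm$. The drift bound gives (11).

*Proof of (12).* Let $\varphi(t)=\ell(te_j)$. Then $\varphi\le0$ on $[0,1]$, $\varphi(0)=-s$ and $\varphi'(0)=a_j$. Proposition 5(d) and (14) give $|\varphi''|\le2PW$. Taylor's formula at $\beta=P^{-6}$, together with (15), gives
$$a_j\le s/\beta+PW\beta\le3P^7m.$$
Now (12) follows from $\sum_ja_j=2\sum_j\max\{a_j,0\}-\sum_j|a_j|$ and $\sum_j|a_j|\ge1$.

*Proof of (13).* We first show that $\|b\|_*\le2P^{27}\Lambda$. There are two cases.

- If $\|u\|\le P^{-2}$, Proposition 5(c) gives $\|A_u-I\|\le1/2$. Hence $\|b\|_*\le2\|a\|_*\le2\Lambda$.
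- Otherwise $|u|\ge P^{-3}$, by (10). Then (14) and (15) give $|b|\le P^2W/(\theta|u|)\le2P^{27}$.

For $v\in K$ and $\beta=P^{-39}$, we have $\ell(\beta v)\le0$. By (6),
$$\langle a,v\rangle\le s/\beta+P\beta\|b\|_*\le P^{40}+2P^{-11}\Lambda.\qquad∎$$

### 5.3 Proof of Proposition 7

Let $\gamma=P^{-8}$, and consider the $2d$ boxes
$$\Omega_{i,\pm}=\{w\in[-2,2]^d:\ \pm w_i\ge1/(2\sqrt d)\}.$$
For each box, start from any of its points $w$ and repeat the following $P^{17}$ times. Call Probe$(w/|w|)$. If it returns an exchange point, exchange and restart. If it returns $a$, replace $w$ by the Euclidean projection of $w-\frac\gamma2a$ onto the box. If all $2d$ runs end without an exchange, output $e$.

The total cost is $P^{O(1)}$. Suppose, for a contradiction, that $\Lambda\ge P^{50}$ at output. Choose $v\in K$ with $|v|=\Lambda$, and put
$$z=v/\Lambda+\gamma(1,\dots,1).$$
This point lies in one of the boxes. At each iteration in that box, Lemma 8 gives
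$$\langle a,w\rangle\ge\frac m{2\sqrt d}-2\sqrt d\,P^{-9},\qquad\langle a,z\rangle\le P^{-9}+\frac{6dm}P-\gamma.$$
Hence $\langle a,w-z\rangle\ge\gamma/2$. So each update decreases $|w-z|^2$ by at least $\gamma^2/4$.

Initially $|w-z|^2\le16d$, whereas $P^{17}\gamma^2/4=P/4>16d$. This is a contradiction. Thus $\Lambda<P^{50}$, and $K\subset P^{50}\square_e$. ∎

## 6. The optimization algorithm

### 6.1 Centring

**Lemma 9.** *Let $K\subset B(x,\delta)$ be a $D$-tame body. Let $e_1,\dots,e_d\in K$ be a basis with $K\subset P^{50}\square_e$. Put*
$$\tau=P^{-52},\qquad u=\tfrac\tau2\textstyle\sum_je_j,\qquad x'=\exp_xu,\qquad e'_j=(d\exp_x)_ue_j.$$
*Then $x'\in K$, $\operatorname{dist}(x,x')\le\delta/2$, and*
$$\tfrac\tau8\,\square_{e'}\subset\log_{x'}K\subset P^{51}\square_{e'}.\tag{16}$$

*Proof.* By Proposition 5(b), $u+y\in K$ whenever $|y|_\infty\le\tau/4$. Also $|u|_x\le d\tau\delta/2\le\delta/2$.

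In the basis $e'$, the set $\log_{x'}K$ has the same coordinates as $L(u,K)$ has in the basis $e$. The outer inclusion therefore follows from (3).

For $|y|_\infty\le\tau/4$, write $L(u,u+y)=y+\mathcal E(y)$. By (1) and Proposition 5(c),
$$|\mathcal E(y)|_\infty\le P^{50}\cdot P\,(d\tau/4)^2\le\tau/8.$$
For $|z|_\infty\le\tau/8$, the map $y\mapsto z-\mathcal E(y)$ thus sends the cube $|y|_\infty\le\tau/4$ into itself. A Brouwer fixed point satisfies $L(u,u+y)=z$. ∎

### 6.2 Separation for sublevel sets

Let $\rho\le r$ satisfy the assumptions of Section 2 at every $x\in Q$, and fix $\delta\le c_0\rho$. For $x\in Q$ and $\lambda\ge f(x)$, define
$$K(x,\lambda)=\{y\in Q\cap B(x,\delta):\ f(y)\le\lambda\}.$$
By standard comparison, balls of radius at most $10\delta$ near $x$ are g-convex, and squared distances are convex at this scale. In particular, $K(x,\lambda)$ is compact and g-convex. Membership takes at most one query.

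To implement (9), let $y=\exp_xu\notin K(x,\lambda)$, with $|u|_x\le2\delta$. We find $g\ne0$ with $\langle g,\log_yz\rangle\le0$ for all $z\in K(x,\lambda)$, and set $b=(d\exp_x)_u^{\mathsf T}g$.

If $y$ lies in both $Q$ and $B(x,\delta)$, then $f(y)>\lambda$, and a subgradient at $y$ works.

Otherwise, let $\pi$ be a radial projection of $y$ onto one of the two balls that misses $y$. It is a nearest point of that ball, so $\operatorname{dist}(y,\pi)\le2\delta$. For $z\in K(x,\lambda)$, the first variation formula gives $\langle\log_\pi y,\log_\pi z\rangle\le0$. Thus the convex function $\operatorname{dist}(\cdot,z)^2$ has nonnegative derivative at the start of the geodesic from $\pi$ to $y$. Its derivative at the end is then also nonnegative. This says that $g=-\log_y\pi$ works.

### 6.3 Phases

The state is a triple $(x,\lambda,e^0)$ with $x\in Q$, $f(x)\le\lambda$, and
$$\square_{e^0}\subset\log_xK(x,\lambda)\subset P^{104}\square_{e^0}.\tag{17}$$
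Initially, $x=x_0$, $\lambda=f(x_0)+M\delta$, and $e^0$ is an orthonormal basis scaled by $\delta/\sqrt d$. Then $K(x,\lambda)=B(x_0,\delta)$, so (17) holds. Also $\lambda-f^*\le2Mr$.

A *phase* applies Proposition 7 and then Lemma 9 to $K=K(x,\lambda)$. The new state is
$$\Big(x',\quad\lambda'=\tfrac12(\lambda+f(x')),\quad\tfrac\tau{16}e'\Big).$$

**Lemma 10.** *If $K$ is $D$-tame, a phase takes $P^{O(1)}$ operations and preserves (17). Moreover,*
$$\lambda-\lambda'=\lambda'-f(x')\ge\mu(\lambda-f^*),\qquad\mu:=\frac{\delta}{8rP^{104}}.\tag{18}$$

*Proof.* The cost follows from Proposition 7 and Section 6.2. Let $K'=K(x',\lambda')$.

If $z\in K$, the midpoint of $x'$ and $z$ lies in $Q\cap B(x',\delta)$ and has value at most $\lambda'$. If $z\in K'$, that midpoint lies in $Q\cap B(x',\delta/2)\subset B(x,\delta)$ and has value at most $\lambda$. Therefore
$$\tfrac12\log_{x'}K\subset\log_{x'}K'\subset2\log_{x'}K.$$
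By (16), $\frac\tau{16}\square_{e'}\subset\log_{x'}K'\subset2P^{51}\square_{e'}$. The ratio of these two scales is $32P^{103}\le P^{104}$, so (17) is preserved.

Let $x^*$ minimize $f$ on $Q$. Let $z$ be the point at fraction $\delta/(2r)$ along the geodesic from $x$ to $x^*$. Then $z\in K$ and
$$f(z)\le\lambda-\frac\delta{2r}(\lambda-f^*).$$
Put $\beta=P^{-104}$. By (16), the point $\exp_{x'}(-\beta\log_{x'}z)$ also lies in $K$. Convexity along the geodesic from this point through $x'$ to $z$ gives
$$f(x')\le\frac{\lambda+\beta f(z)}{1+\beta}\le\lambda-\frac{\beta\delta}{4r}(\lambda-f^*).$$
This is (18). ∎

By (18), each phase multiplies $\lambda-f^*$ by at most $1-\mu$. So, provided the sets encountered are $D$-tame, the current point is an $\varepsilon$-solution after
$$k_\varepsilon=\lceil\mu^{-1}\ln(2/\varepsilon)\rceil\tag{19}$$
phases.

### 6.4 Proof of Theorem 1

Take $\rho=\min\{r,\kappa^{-1/2}\}$. Any cut point of $x_0$ is either conjugate to $x_0$, or joined to it by two minimizing geodesics. In the first case its distance from $x_0$ is at least $\pi/\sqrt\kappa$. In the second case it lies outside the g-convex ball $Q$. Thus the injectivity radius at $x_0$ is at least $\rho$. By homogeneity, the same holds everywhere.

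Take $\delta=c_3\rho/\sqrt d$ and $D=O(d\log d)$ as in Proposition 6. By (17), every set encountered has nonempty interior, so it is a $D$-tame body. Now $P=d^{O(1)}$ and $r/\delta=O(\sqrt d\,\zeta)$.

By Lemma 10 and (19), $d^{O(1)}\zeta\log(2/\varepsilon)$ phases suffice. Each phase takes $d^{O(1)}$ operations and makes at least one query. ∎

### 6.5 Proof of Theorem 2

Fix $x\in Q$. The derivative bounds and Taylor's formula along radial geodesics give
$$R_z=\sum_{k\ge0}\frac1{k!}(\nabla^kR)_x(z,\dots,z)\qquad(|z|_x<\rho).$$
Extend $|\cdot|_x$ to the Hermitian norm on $V\otimes\mathbb C$. Complexifying a $j$-linear map increases its norm by a factor of at most $2^{j/2}$. So for complex $z$ with $|z|_x<\rho/4$, the series converges, with norm at most
$$2^{3/2}\rho^{-2}\sum_{k\ge0}(\sqrt2/4)^k\le16\rho^{-2}.$$
Hence $N=4|\cdot|_x/\rho$ is a control norm.

Take $\delta=c_0\rho/4$ and $D=\max\{d,D_0,\lceil2\log_2(1/\varepsilon)\rceil\}$. Run at most $k_\varepsilon$ phases. Stop early if a phase ends with $\lambda'-f(x')\le\mu\varepsilon Mr$. In that case, (18) gives $f(x')-f^*\le\lambda-f^*\le\varepsilon Mr$.

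It remains to check that $K=K(x,\lambda)$ is $D$-tame whenever a phase begins. The inequality $N\le c_0\|\cdot\|$ follows from $K\subset B(x,\delta)$.

For the other inequality, put $h=\mu\varepsilon r/2=\varepsilon\delta/(16P^{104})$. The initialization and the stopping rule ensure that $\lambda-f(x)\ge2hM$. So $K\supset Q\cap B(x,2h)$.

This set contains a metric ball of radius $h$: move its centre from $x$ towards $x_0$ by the distance $\min\{h,\operatorname{dist}(x,x_0)\}$. Since $\exp_x$ is $2$-Lipschitz, $\log_xK$ contains a $|\cdot|_x$-ball of radius $h/2$. The symmetric convex set $C$ then contains the centred ball of that radius. Thus
$$\|v\|\le\frac{\rho}{2h}N(v)=\frac{32P^{104}}{c_0\varepsilon}N(v)\le2^DN(v),$$
because $32P^{104}/c_0\le2^{D/2}$ and $1/\varepsilon\le2^{D/2}$.

So Lemma 10 applies to every phase. By (19), the total cost is
$$P^{O(1)}\,\frac r\rho\,\log\frac2\varepsilon=\frac r\rho\Big(d+\log\frac1\varepsilon\Big)^{O(1)}.\qquad∎$$

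### 6.6 Proof of Theorem 3

Let $\Delta=\operatorname{diam}X$, $\rho=\min\{\Delta,\kappa^{-1/2}\}$ and $\delta=c_3\rho/\sqrt d$. Choose an interior point $x$ of $X$, and let $K=X\cap B(x,\delta)$. By Proposition 6, $K$ is tame with $P=d^{O(1)}$.

A basis in $K$ with maximal absolute determinant satisfies $K\subset\square_e$. So Lemma 9 provides $x'$ and $e'$ satisfying (16). Since $B(x',\delta/2)\subset B(x,\delta)$, g-convexity gives $\frac{\delta}{2\Delta}\log_{x'}X\subset\log_{x'}K$. Hence
$$\tfrac\tau8\,\square_{e'}\subset\log_{x'}X\subset\frac{2\Delta}{\delta}P^{51}\square_{e'}.$$
Take $x'$ as the centre, and let $E$ be the ball of radius $\tau/8$ in the coordinates $e'$. Since $\square_{e'}\subset(8\sqrt d/\tau)E$ and $\Delta/\rho\le1+\Delta\sqrt\kappa$, the theorem follows. ∎

## References

1. Z. Allen-Zhu, A. Garg, Y. Li, R. Oliveira, A. Wigderson. Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. STOC 2018.
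2. P. Bürgisser, C. Franks, A. Garg, R. Oliveira, M. Walter, A. Wigderson. Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. FOCS 2019.
3. C. Criscitiello. Tight lower bounds for Lipschitz geodesically convex optimization on hyperbolic space. arXiv:2610.26815.
4. C. Criscitiello, N. Boumal. Curvature and complexity: better lower bounds for geodesically convex optimization. COLT 2023; arXiv:2306.02959.
5. C. Criscitiello, D. Martínez-Rubio, N. Boumal. Open problem: polynomial linearly-convergent method for g-convex optimization? COLT 2023; arXiv:2307.12743.
6. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
7. S. Helgason. *Differential Geometry, Lie Groups, and Symmetric Spaces.* Academic Press, 1978.
8. H. Hirai, H. Nieuwboer, M. Walter. Interior-point methods on manifolds: theory and applications. FOCS 2023; arXiv:2303.04771.
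9. H. W. Lenstra, Jr. Integer programming with a fixed number of variables. *Math. Oper. Res.* 8 (1983).
10. D. Martínez-Rubio. Global Riemannian acceleration in hyperbolic and spherical spaces. ALT 2022.
11. A. Rusciano. A Riemannian corollary of Helly's theorem. arXiv:1804.10738.
12. D. R. Wilhelmsen. A Markov inequality in several dimensions. *J. Approx. Theory* 11 (1974).
13. W. Wu et al. Geodesically convex optimization in hyperbolic space: matching lower bounds. arXiv:2610.12184.
14. Zhang, Yang, Zhu, Zhang. One-shot Klein cutting planes for Lipschitz geodesically convex optimization in hyperbolic space. Preprint, 2026; bound quoted from [13].
15. H. Zhang, S. Sra. First-order methods for geodesically convex optimization. COLT 2016.
16. D. Zhou, M. Sugiyama. Centered weak discrete Riemannian gradients: a unified framework for Riemannian optimization. arXiv preprint, August 2026.
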